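\documentclass[12pt,twoside]{article}
\usepackage{amssymb,latexsym,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\head}[1]{\vskip1mm\noindent{\bf #1 :}}
\begin{document}
\title{\bf Classification of Albert algebras and of some exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
{\it We prove that Albert algebras over an arbitrary field are classified up to isomorphism by their invariants $f_3$, $f_5$ and $g_3$. This answers a question of Serre, often called the Serre-Rost problem. It follows that these invariants classify the algebraic groups of type $F_4$, and that a torsor under such a group has a rational point if it has a zero-cycle of degree one. We also prove that $f_3$ and $g_3$ classify Albert algebras up to isotopy. Hence they classify the simply connected groups that are strongly inner of type $E_6$, and those with Tits index $E^{78}_{8,2}$ or $E^{78}_{7,1}$. The proof combines a subform theorem for plane cubics, a descent along field extensions of degree prime to $3$, and the rationality of the variety of embeddings of a cubic field into an Albert algebra.}
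\end{abstract}

\section{\bf Introduction}
The purpose of this paper is to classify Albert algebras over an arbitrary field $k$ by their invariants. Every simple algebraic group of type $F_4$ over $k$ is the automorphism group of a unique Albert algebra. The structure groups of Albert division algebras occur as the anisotropic kernels of the groups with Tits index $E^{78}_{8,2}$ and $E^{78}_{7,1}$. Thakur (\cite{Th1}) proved that the structure group of a first Tits construction is $R$-trivial, and deduced the Kneser-Tits conjecture for the corresponding groups of type $E_7$ and $E_8$. The general case was settled in (\cite{ACP}) and (\cite{Th2}). These results describe the rational points of a given group. We address the problem of deciding when two such groups are isomorphic.

An Albert algebra $A$ has two invariants mod $2$, the Pfister forms $f_3(A)$ and $f_5(A)$, and an invariant mod $3$, the class $g_3(A)\in H^3(k,\mathbb{Z}/3(2))$ constructed by Rost (\cite{R1}). Serre asked in (\cite{Se}, \S 9.4) whether they determine $A$. This is the {\bf Serre-Rost problem}; see (\cite{P2}, \S 14) for its history and (\cite{PT}, \S 3) for a recent account. We prove that the answer is yes, in every characteristic.

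We recall what was known. For reduced Albert algebras the result goes back to Springer (see \cite{SV}, \S 5.8). Parimala, Sridharan and Thakur (\cite{PST}) proved it for two algebras that have a $9$-dimensional subalgebra in common, and Petersson (\cite{P1}) removed the restrictions on the characteristic. Rost (\cite{R2}) showed, in characteristic different from $2$ and $3$, that two algebras with the same invariants become isomorphic over an extension of degree dividing $3$, and also over an extension of degree prime to $3$. A related result on zero-cycles for groups of type $E_6$ is in (\cite{GPS}, \S 10), and further evidence was reported in (\cite{CLP}). The problem had remained open even for first Tits constructions.

\head{The method} A cubic subfield $L$ of $A$ gives a decomposition $A=L\oplus V$, where $V$ carries a quadratic form $Q$ over $L$ and a cubic form $N$ over $k$. Let $A'=L\oplus V'$ have the same invariants as $A$. A nonzero solution of
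\begin{equation}\label{system}
Q(z)=Q'(z'),\qquad N(z)=N'(z')\qquad (z\in V,\ z'\in V')
\end{equation}
gives a common $9$-dimensional subalgebra, and hence an isomorphism. The graph of this isomorphism is a linear space of solutions, of half the dimension of $V\oplus V'$. So one solution produces a very large linear space of solutions. This allows us to imitate Springer's proof of his theorem on extensions of odd degree, although one of the equations is cubic: when $Q\cong Q'$, a solution of degree $n>1$ prime to $3$ leads to a solution of degree at most $n/2$, again prime to $3$.

The descent needs a solution to start from. We get one from an analogue of the Cassels-Pfister subform theorem for plane cubics. This step gives a new proof of Rost's theorem on extensions of degree prime to $3$, so we do not rely on the preprint (\cite{R2}). To arrange that $Q\cong Q'$ without passing to an isotope, we use $R$-equivalence on the variety of embeddings of $L$ into a reduced Albert algebra.

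\head{Remark} Serre also asked which triples $(f_3,f_5,g_3)$ occur. We do not treat that question.

\head{Plan of the paper} In \S 2 we collect the known facts that we use and state our results. From \S 3 to \S 6 the base field has characteristic $0$. \S 3 studies the form $Q$. In \S 4 we prove the subform theorem and solve (\ref{system}) over an extension of degree prime to $3$. The descent is carried out in \S 5 and gives the classification up to isotopy. In \S 6 we bring in $f_5$ and prove the main theorem in characteristic $0$. \S 7 extends both classifications to positive characteristic, and \S 8 derives the consequences for exceptional groups.

\section{\bf Preliminaries and results}
Our references for Albert algebras are (\cite{GPR}), (\cite{KMRT}) and (\cite{SV}), and for quadratic forms (\cite{Lam}). A subscript denotes extension of scalars.

\head{Albert algebras} An Albert algebra $A$ has a cubic norm $N$, an adjoint $x\mapsto x^{\#}$ with $x^{\#\#}=N(x)x$, and a nondegenerate trace form $T$. We put $x\times y=(x+y)^{\#}-x^{\#}-y^{\#}$ and $T(x)=T(x,1)$. The trilinear form $T(x,y\times z)$ is the full polarization of $N$. An element $x\neq 0$ has {\bf rank one} if $x^{\#}=0$.

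Either $N$ is anisotropic and $A$ is a division algebra, or $A$ contains elements of rank one and is {\bf reduced}. In the second case $A\cong\mathcal{H}_3(C,\gamma)$, for an octonion algebra $C$ with norm $n$ and trace $t$, and $\gamma=(\gamma_1,\gamma_2,\gamma_3)\in (k^*)^3$. For $x=\sum\alpha_ie_{ii}+\sum u_i[jl]$, where $(ijl)$ runs over the cyclic permutations of $(123)$, we have
\begin{equation}\label{coord}
\begin{aligned}
N(x)&=\alpha_1\alpha_2\alpha_3-\sum\gamma_j\gamma_l\alpha_in(u_i)+\gamma_1\gamma_2\gamma_3t(u_1u_2u_3),\\
x^{\#}&=\sum(\alpha_j\alpha_l-\gamma_j\gamma_ln(u_i))e_{ii}+\sum(\gamma_i\overline{u_ju_l}-\alpha_iu_i)[jl].
\end{aligned}
\end{equation}
In characteristic $0$ the coordinates can be chosen so that $e_{11}$ is any given primitive idempotent (\cite{SV}, \S 5.4). We write $\mathcal{H}_3(C)$ when all $\gamma_i=1$. The algebra is {\bf split} if $C$ is split.

\head{Isotopes and the structure group} For invertible $c\in A$, we denote by $A^{[c]}$ the isotope of $A$ with identity element $c$. Its norm is $N(c)^{-1}N$. Over an infinite field, two Albert algebras are isotopic if and only if their norms are similar, and a norm similarity is an isomorphism if and only if it maps $1$ to $1$. The norm similarities of $A$ form the structure group $Str(A)$, the group of rational points of a connected reductive group {\bf Str}$(A)$. It contains the operators $U_a$ for invertible $a$. If $A$ is split, $Str(A)$ is transitive on the elements of rank one.

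\head{The invariants} We use the following facts. For their validity in all characteristics see (\cite{P2}, \S 13), (\cite{PR1}), (\cite{PR2}) and (\cite{PR3}).
\begin{enumerate}
\item[(I1)] The invariants $f_3$, $f_5$, $g_3$ commute with extension of scalars. Isotopic algebras have the same $f_3$ and the same $g_3$. For $\mathcal{H}_3(C,\gamma)$ we have $f_3=n$ and $f_5=\langle 1,\gamma_1\gamma_2,\gamma_2\gamma_3,\gamma_3\gamma_1\rangle\otimes n$.
\item[(I2)] Reduced Albert algebras are classified up to isotopy by $f_3$, and up to isomorphism by $f_3$ and $f_5$ (\cite{GPR}, 41.8, 41.21).
\item[(I3)] $A$ is reduced if and only if $g_3(A)=0$. It is a first Tits construction if and only if $f_3(A)$ is hyperbolic, and $g_3(J(D,\lambda))=[D]\cup(\lambda)$ (\cite{KMRT}, \S 40).
\item[(I4)] In characteristic $0$, Albert algebras with isometric trace forms have the same $f_3$ and $f_5$ (\cite{KMRT}, \S 40).
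\end{enumerate}
By (I3), a division algebra remains a division algebra over an extension of degree prime to $3$, and over a purely transcendental extension. A reduced first construction is split.

\head{Subalgebras} Let $k$ have characteristic $0$. A proper subalgebra of an Albert division algebra is $k$, a cubic field, or the $9$-dimensional algebra $(B,\sigma)_+$ of symmetric elements in an algebra $B$ of degree $3$ with a unitary involution $\sigma$. If the center $Z$ of $B$ is $k\times k$, then $(B,\sigma)_+=D_+$ for a central division algebra $D$ of degree $3$. The next theorem combines the classification theorem and the Skolem-Noether theorem of (\cite{PST}). We recall the argument.

\begin{theorem}\label{PST} Let $A$, $A'$ be Albert division algebras over a field of characteristic $0$, with the same $f_3$ and the same $g_3$. Then any isomorphism from a $9$-dimensional subalgebra of $A$ to a subalgebra of $A'$ extends to an isomorphism $A\rightarrow A'$.
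\end{theorem}
\begin{proof} Identify both subalgebras with $(B,\sigma)_+$. Then $A=J(B,\sigma,u,\mu)$ and $A'=J(B,\sigma,u',\mu')$ are second Tits constructions with first summand $(B,\sigma)_+$. For $w\in B^*$, the map $(b,x)\mapsto(b,xw)$ is an isomorphism
$$J(B,\sigma,wu\sigma(w),\mu N_B(w))\rightarrow J(B,\sigma,u,\mu).$$
The form $f_3(A)$ is the Pfister form of the involution $\sigma_u=Int(u)\circ\sigma$, and it determines this involution up to conjugacy (\cite{KMRT}, 19.6). So $u'=a\,wu\sigma(w)$ for some $a\in k^*$ and $w\in B^*$. Taking reduced norms shows that $a$ is a norm from $Z$. Hence we may assume $u'=u$, and then $\mu'/\mu\in Z$ has norm $1$. Since $[B]\cup(\mu'/\mu)=0$ over $Z$, the theorem of Merkurjev and Suslin (\cite{MS}) shows that $\mu'/\mu$ is a reduced norm. By (\cite{KMRT}, 40.13) it is the reduced norm of some $w$ with $wu\sigma(w)=u$. This $w$ gives the required isomorphism.
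\end{proof}

\noindent
We can now state our results. The first is the {\bf Main theorem}.

\begin{theorem}\label{Main} Two Albert algebras over an arbitrary field are isomorphic if and only if they have the same invariants $f_3$, $f_5$ and $g_3$.
\end{theorem}
\begin{theorem}\label{Isotopy} Two Albert algebras over an arbitrary field are isotopic if and only if they have the same invariants $f_3$ and $g_3$.
\end{theorem}
\begin{corollary}\label{F4} Groups of type $F_4$ over any field are classified by $f_3$, $f_5$ and $g_3$. A torsor under such a group is trivial if it has a zero-cycle of degree one.
\end{corollary}
\begin{corollary}\label{E8} Over any field, the simple, simply connected groups in each of the following classes are classified by the invariants $f_3$ and $g_3$ of the associated Albert algebra: the strongly inner groups of type $E_6$, the groups with Tits index $E^{78}_{7,1}$, and the groups with Tits index $E^{78}_{8,2}$.
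\end{corollary}
\noindent
By (I1), (I2) and (I3), we only have to prove the ``if'' parts of the two theorems, and only for division algebras.

\section{\bf Cubic subfields and quadratic forms}
From here to the end of \S 6, the field $k$ has characteristic $0$. A {\bf pair} $(A,L)$ is an Albert algebra $A$ with a given embedding of a cubic field extension $L$ of $k$. We call it a {\bf division pair} if $A$ is a division algebra.

\head{The Springer decomposition} Let $V$ be the orthogonal complement of $L$ for the trace form. By (\cite{KMRT}, \S 38.A), the rule $\ell z=-\ell\times z$ makes $V$ an $8$-dimensional vector space over $L$. For $z\in V$ we have $z^{\#}=-Q(z)+\beta(z)$, where $\beta(z)\in V$ and $Q$ is a nondegenerate quadratic form over $L$. Moreover
\begin{equation}\label{springer}
N(\ell+z)=N_L(\ell)-T_L(\ell Q(z))+N(z)\qquad(\ell\in L,\ z\in V).
\end{equation}
We call $Q$ the {\bf form of the pair}. For a second pair $(A',L)$ we write $V'$, $Q'$, $N'$.

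The trace form of $A$ is the orthogonal sum of that of $L$ and $2T_L\circ Q$. So (I4) gives
\begin{equation}\label{Qf}
Q\cong Q'\ \Longrightarrow\ f_3(A)=f_3(A')\ \text{ and }\ f_5(A)=f_5(A').
\end{equation}

\begin{lemma}\label{nine} Let $(A,L)$ be a division pair and $0\neq z\in V$. Then $S_z=L\oplus Lz\oplus L\beta(z)$ is a $9$-dimensional subalgebra of $A$. If $(A',L)$ is a division pair and $(z,z')$ solves $(\ref{system})$, then there is an isomorphism $S_z\rightarrow S_{z'}$ which is the identity on $L$.
\end{lemma}
\begin{proof} Define $\phi:L^3\rightarrow A$ by $\phi(\ell_0,\ell_1,\ell_2)=\ell_0+\ell_1z+\ell_2\beta(z)$. Over $\overline{k}$, identify $A$ with $\mathcal{H}_3(C)$ so that $L$ becomes the diagonal. Write $z=\sum u_i[jl]$, and put $n_i=n(u_i)$, $w_i=\overline{u_ju_l}$ and $\nu=t(u_1u_2u_3)$. Then $Q(z)=(n_1,n_2,n_3)$, $N(z)=\nu$ and $\beta(z)=\sum w_i[jl]$. The alternative and Moufang identities give
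$$\overline{u_jw_l}=n_ju_i,\qquad\overline{w_ju_l}=n_lu_i,\qquad\overline{w_jw_l}=\nu u_i-n_iw_i,$$
$$n(w_i)=n_jn_l,\qquad t(u_i\overline{w_i})=\nu.$$
By (\ref{coord}), it follows that $\phi(p)^{\#}=\phi(p^{\sharp})$ for a quadratic map $p\mapsto p^{\sharp}$ of $L^3\otimes\overline{k}$, and that both this map and $N\circ\phi$ depend only on $Q(z)$ and $N(z)$.

So the image of $\phi$ is a subalgebra which properly contains $L$. It must have dimension $9$, and $\phi$ is injective. As $N'(z')=N(z)\neq0$, the same holds for the map $\phi'$ defined by $z'$. The bijection $\phi'\phi^{-1}$ is the identity on $L$ and preserves adjoints and norms, so it is an isomorphism.
\end{proof}

\begin{lemma}\label{scale} Let $(A,L)$ be a pair and $c\in L^*$. Embed $L$ in $A^{[c]}$ by $\ell\mapsto c\ell$. The form of this pair is isometric to $c^{\#}Q$.
\end{lemma}
\begin{proof} The space $V$ consists of the vectors in whose direction the derivative of $N$ vanishes at all points of $L$. So it is the same for $A$ and $A^{[c]}$. By (\ref{springer}),
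$$N(c)^{-1}N(c\ell+z)=N_L(\ell)-T_L\big(\ell\,(c^{\#})^{-1}Q(z)\big)+N(c)^{-1}N(z).$$
Thus the new form is $(c^{\#})^{-1}Q$ as a map $V\rightarrow L$. A nondegenerate quadratic form over $L$ determines the action of $L$ on its space, so this action is unchanged. Finally $(c^{\#})^{-1}Q\cong c^{\#}Q$.
\end{proof}

\noindent
The next lemma is close to the Skolem-Noether theorem of Garibaldi and Petersson (\cite{GP}). We prove it with quadratic forms.

\begin{lemma}\label{similar} Let $(A,L)$ and $(A',L)$ be pairs with $f_3(A)=f_3(A')$. Then $Q'\cong c^{\#}Q$ for some $c\in L^*$.
\end{lemma}
\begin{proof} Put $n=f_3(A)$. Let $\Delta$ be the discriminant algebra of $L$, with norm form $n_{\Delta}=\langle1,-\delta\rangle$. Regard $L\otimes L$ as an algebra over its second factor. Then $L\otimes L=L\times M$ with $M\cong\Delta\otimes L$. For $s\in L$, let $\widetilde{s}$ be the component of $s\otimes1$ in $M$, so that $N_{M/L}(\widetilde{s})=s^{\#}$. Let $Q_M$ be the extension of $Q$ along $s\mapsto\widetilde{s}$.

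The element $e=(1,0)\in L\times M$ is a primitive idempotent of $A_L$. Its Peirce $0$-space is $M\oplus V$, and its Peirce $\frac12$-space is $V\otimes_LM$. On these two spaces the quadratic form $x\mapsto T(x^{\#})$ is $n_{\Delta}\perp-Q$ and $-T_{M/L}\circ Q_M$ respectively. Compute the same two forms from (\ref{coord}), in coordinates with $e=e_{11}$. With $s=\gamma_2\gamma_3\in L^*$ we get
\begin{equation}\label{witt}
Q=n_{\Delta}+s\,n\ \text{ in }W(L),\qquad T_{M/L}\circ Q_M\ \text{ is similar to }\langle1,s\rangle\otimes n.
\end{equation}
Both statements remain true if $s$ is multiplied by a nonzero value of $n_L$. The $10$-dimensional form $n_{\Delta}\perp s\,n$ is Witt equivalent to $Q$, so it is isotropic. We may therefore assume that $-s$ is a value of $n_{\Delta}$ over $L$.

Since $n_{\Delta}$ is hyperbolic over $M$, we have $Q_M\cong\widetilde{s}\,n_M$. The transfer of $\langle\widetilde{s}\rangle$ is a binary form of determinant $\delta s^{\#}$. So by (\ref{witt}) the Pfister forms $\langle1,\delta s^{\#}\rangle\otimes n$ and $\langle1,s\rangle\otimes n$ are similar, and hence isometric. By cancellation, $\delta N_L(s)$ is a similarity factor of $n_L$.

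Choose $s'$ in the same way for $A'$, and put $c=s'/s$. Then $c$ is a norm from $\Delta\otimes L$, and so is $N_L(c)$. Also $N_L(c)$ is a similarity factor of $n_L$. As $c^{\#}=N_L(c)c^{-1}$, we obtain $c^{\#}Q=n_{\Delta}+s'n=Q'$ in $W(L)$.
\end{proof}

\begin{proposition}\label{match} Let $(A',L)$ be a pair, and let $A$ be an Albert algebra such that $f_3(A)=f_3(A')$ and $A_L$ is reduced. Then $L$ embeds in an isotope of $A$ with form isometric to $Q'$.
\end{proposition}
\begin{proof} Let $x\in A_L$ have rank one, and let $x_1,x_2,x_3\in A_{\overline{k}}$ be its conjugates. The rational points of $R_{L/k}(\text{\bf Str}(A)_L)$ are Zariski dense, and over $\overline{k}$ this group is transitive on triples of elements of rank one. So we can choose $x$ with $a=T(x_1,x_2\times x_3)\neq0$.

Define $j:L\rightarrow A$ by $j(\ell)=\sum\ell_ix_i$, where the $\ell_i$ are the conjugates of $\ell$. Then $N(j(\ell))=aN_L(\ell)$. Hence, if $\theta$ generates $L$, the element $j(\theta)$ of $A^{[j(1)]}$ has the same characteristic polynomial as $\theta$. So $L$ embeds in this isotope. Now apply Lemmas \ref{similar} and \ref{scale}.
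\end{proof}

\section{\bf Plane cubics and extensions of degree prime to $3$}
We begin with the subform theorem.

\begin{theorem}\label{subform} Let $A$ be an Albert division algebra over $k$ which is a first construction. Let $X\subset\mathbb{P}^2_k$ be a smooth cubic curve with equation $\Phi=0$, and assume that $A$ is reduced over $k(X)$. Then there is a linear map $y:k^3\rightarrow A$ with $N\circ y=a\Phi$ for some $a\in k^*$.
\end{theorem}
\begin{proof} An element of rank one in $A_{k(X)}$ spans a line subbundle $\cF$ of $A\otimes\cO_X$, all of whose fibres are spanned by elements of rank one. In particular $A$ is split over the residue field of every closed point of $X$. So all closed points have degree divisible by $3$. Write $\deg\cF=-3j$ with $j\geq0$, and choose $\cF$ so that $j$ is minimal.

For $f$ of rank one, consider the symmetric bilinear form $(x,x')\mapsto T(f,x\times x')$. When $f=e_{11}$ in the split algebra $\mathcal{H}_3(C)$, this is the polar form of $\alpha_2\alpha_3-n(u_1)$. It has rank $10$, and its radical is given by $\alpha_2=\alpha_3=u_1=0$. By (\ref{coord}), $N$ vanishes on the radical. The radical also contains a $4$-dimensional subspace on which the adjoint vanishes, namely the elements $u_2[31]$ with $u_2$ in a maximal totally isotropic subspace of $C$. These properties are preserved by norm similarities, so they hold for every $f$ of rank one in a split algebra.

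Letting $f$ run through $\cF$, we get a form on $A\otimes\cO_X$ with values in $\cF^{-1}$. Its radical is a subbundle $\cT$ of rank $17$ on which $N$ vanishes. The quotient has rank $10$ and carries a nondegenerate form with values in $\cF^{-1}$, so it has degree $15j$. Thus $\deg\cT=-15j$. As $X$ has genus one and $\cO_X(1)$ has degree $3$, the Riemann-Roch theorem gives
\begin{equation}\label{RR}
\dim_kH^0(X,\cT(m))\geq51m-15j.
\end{equation}

\noindent
{\bf Claim :} $j\leq3$. Suppose $j\geq4$ and put $m=\lfloor j/2\rfloor$. If $j$ is odd, the bound in (\ref{RR}) is $(21j-51)/2>0$, and we take any nonzero section $y$ of $\cT(m)$. If $j$ is even, the bound is $21j/2\geq42$. In this case let $P$ be the intersection of $X$ with a line; it is a closed point of degree $3$. To lie in a given $4$-dimensional subspace of the fibre of $\cT(m)$ at $P$ is a set of $13\cdot3=39$ linear conditions over $k$. So we can take $y\neq0$ such that $y^{\#}$ vanishes at $P$.

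If $y^{\#}=0$, then $y$ has rank one and spans a line subbundle of degree at least $-3m>-3j$. Otherwise $y^{\#}$ has rank one, because $y^{\#\#}=N(y)y=0$. It is a section of $A\otimes\cO_X(2m)$, and vanishes at $P$ when $j$ is even. For either parity it spans a line subbundle of degree at least $-3(j-1)$. This contradicts the minimality of $j$ and proves the claim.

By (\ref{RR}) there is now a nonzero section $y$ of $\cT(1)$. Sections of $A\otimes\cO_X(1)$ are linear maps $k^3\rightarrow A$. The cubic form $N\circ y$ vanishes on $X$, so it equals $a\Phi$ with $a\in k$. Since $N$ is anisotropic, $a\neq0$.
\end{proof}

\noindent
A field is {\bf $3$-special} if the degree of each of its finite extensions is a power of $3$. The fixed field of a Sylow pro-$3$ subgroup of the absolute Galois group of $k$ is $3$-special, and is a union of extensions of $k$ of degree prime to $3$. We call it a {\bf $3$-special closure} of $k$. Over a $3$-special field every Albert algebra is a first construction, and every element of a finite extension is a square.

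\begin{lemma}\label{normalize} Let $k$ be $3$-special, let $(A,L)$ be a division pair, and let $L_0$ be the kernel of $T_L$. Let $y:L_0\rightarrow A$ be linear with $N\circ y=aN_L|_{L_0}$ for some $a\in k^*$. Then there is $g\in Str(A)$ such that $g(y(m))=m$ for all $m\in L_0$.
\end{lemma}
\begin{proof} Let $m_0,m_1$ be a basis of $L_0$ and put $\theta=m_1/m_0$. Write $y(m_0)=b^2=U_b(1)$ with $b$ in the field generated by $y(m_0)$. Replacing $y$ by $U_b^{-1}\circ y$, we may assume $y(m_0)=1$. Then $x=y(m_1)$ has the same characteristic polynomial as $\theta$.

By Lemma \ref{nine}, $x$ and $\theta$ lie in a $9$-dimensional subalgebra. This subalgebra has the form $D_+$, as $k$ has no quadratic extension. The elements $x$ and $\theta$ are conjugate in $D$, and by Theorem \ref{PST} the conjugation extends to an automorphism of $A$. So we may also assume $y(m_1)=\theta$. Finally apply $U_d$, where $d\in L$ and $d^2=m_0$. It acts on $L$ as multiplication by $m_0$.
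\end{proof}

\begin{proposition}\label{start} Let $(A,L)$ and $(A',L)$ be division pairs with $g_3(A)=g_3(A')$. Then $(\ref{system})$ has a nonzero solution over a finite extension of $k$ of degree prime to $3$.
\end{proposition}
\begin{proof} We may replace $k$ by a $3$-special closure, and must then find a solution over $k$. The form $Q'$ is isotropic. Choose $z'\neq0$ with $Q'(z')=0$, and put $\nu=N'(z')\in k^*$. Assume, for a contradiction, that
\begin{equation}\label{assume}
\text{there is no $z\in V$ with $Q(z)=0$ and $N(z)=\nu$.}
\end{equation}

Let $\tau$ be an indeterminate and $K$ a $3$-special closure of $k(\tau)$. Then $(A_K,L_K)$ is a division pair. Consider the cubic form
$$\Phi(m,u)=N_L(m+u\tau/3)+\nu u^3\qquad(m\in(L_0)_K,\ u\in K).$$
In terms of the conjugates of $\ell=m+u\tau/3$, the plane curve $X$ defined by $\Phi$ has equation $\tau^3\ell_1\ell_2\ell_3+\nu(\ell_1+\ell_2+\ell_3)^3=0$. It is smooth because $\tau^3+27\nu\neq0$. By (\ref{springer}), $\Phi(m,u)=N'(\ell+uz')$. So $A'$ is reduced over $K(X)$, and by (I3) so is $A$.

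By Theorem \ref{subform} and Lemma \ref{normalize}, there is a linear map $y:(L_0)_K\oplus K\rightarrow A_K$ with $N\circ y=a\Phi$ and $y(m,0)=m$. Putting $u=0$ shows that $a=1$. Write $y(0,1)=\ell_0+z$ with $\ell_0\in L_K$ and $z\in V_K$. By (\ref{springer}),
$$N_L(m+u\ell_0)-u^2T_L\big((m+u\ell_0)Q(z)\big)+u^3N(z)=N_L(m+u\tau/3)+\nu u^3.$$
The coefficients of $u$ give $T_L(m^{\#}\ell_0)=T_L(m^{\#}\tau/3)$. The elements $m^{\#}$ with $m\in L_0$ span $L$, as one sees over $\overline{k}$ by taking $m=(0,1,-1)$ and its permutations. Hence $\ell_0=\tau/3$. The coefficients of $u^2$ now show that $Q(z)$ is orthogonal to $L_0$, so it is a scalar. Together with the coefficients of $u^3$, this gives
\begin{equation}\label{line}
Q(z)=x\in K,\qquad N(z)=\nu+x\tau.
\end{equation}
In particular $z\neq0$.

The solution $(z,x)$ is defined over an extension of $k(\tau)$ of finite degree $r$ prime to $3$. Let $\Sigma$ be the smooth projective curve with this function field. Each closed point of $\Sigma$ is rational or has degree divisible by $3$. Let $P$ be a rational point, $v$ its valuation, and $v(z)$ the least valuation of a coordinate of $z$. Since $N$ is anisotropic over $k$, we have
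$$v(\nu+x\tau)=3v(z),\qquad v(x)\geq2v(z).$$
We cannot have both $v(x)>0$ and $v(x\tau)>0$. For then $v(z)=0$, and $z(P)$ would contradict (\ref{assume}).

Suppose $v(\tau)\geq0$. If $v(z)<0$, then $3v(z)\geq\min(0,v(x))\geq2v(z)$, which is absurd. So $v(x)\geq2v(z)\geq0$, and therefore $v(x)=0$.

Suppose $v(\tau)<0$. Then $v(x\tau)\leq0$, since $v(x\tau)>0$ would force $v(x)>0$. So $v(x\tau)$ is $0$ or $3v(z)$, and in both cases $v(x)\equiv-v(\tau)\pmod3$.

The polar divisor of $\tau$ has degree $r$, so it contains a rational point, and in particular $x\neq0$. Summing over all closed points of $\Sigma$, we find
$$0=\deg\operatorname{div}(x)\equiv r\pmod3.$$
This is the desired contradiction.
\end{proof}

\section{\bf Descent and classification up to isotopy}
We now come to the key result of the paper.

\begin{theorem}\label{pairs} Let $(A,L)$ and $(A',L)$ be division pairs with $g_3(A)=g_3(A')$ and $Q\cong Q'$. Then there is an isomorphism $A\rightarrow A'$ which is the identity on $L$.
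\end{theorem}
\begin{proof} By (\ref{Qf}), $f_3(A)=f_3(A')$. On the $16$-dimensional $L$-space $W=V\oplus V'$, put
$$q(z,z')=Q(z)-Q'(z'),\qquad h(z,z')=N(z)-N'(z').$$
Then $q$ is a hyperbolic quadratic form over $L$, and $h$ is a cubic form over $k$.

By Proposition \ref{start}, $q$ and $h$ have a common nonzero zero in $W\otimes_kF$ for some extension $F$ of degree $n$ prime to $3$. Choose $n$ minimal. Over $F$ we still have division pairs, so both components of this zero are nonzero. By Lemma \ref{nine} and Theorem \ref{PST}, there is an isomorphism $\phi:A_F\rightarrow A'_F$ which is the identity on $L_F$. It remains to show that $n=1$.

Assume $n>1$. Write $F=k(\theta)$, and let $f\in k[t]$ be the monic minimal polynomial of $\theta$. It is irreducible over $L$. The graph
$$\Gamma=\{(z,\phi(z))\mid z\in V_F\}\subset W\otimes_kF$$
is a subspace of dimension $8$ over the field $L_F$, and both $q$ and $h$ vanish on it.

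\vskip1mm\noindent
{\bf Claim :} There is a nonzero $w\in W[t]$ with $\deg w\leq n/2$, $w(\theta)\in\Gamma$ and $q(w)=0$.

Put $m=\lfloor n/2\rfloor$, and let $H$ be the $L$-space of all $w\in W[t]$ with $\deg w\leq m$ and $w(\theta)\in\Gamma$. As $\Gamma$ has codimension $8n$ over $L$, we have $\dim_LH\geq16(m+1)-8n$. For $w\in H$, the polynomial $q(w)\in L[t]$ has degree at most $2m$ and is divisible by $f$.

If $n$ is odd, then $H\neq0$ and $2m<n$, so any nonzero $w\in H$ will do. If $n$ is even, then $\dim_LH\geq16$ and $q(w)=q(w_m)f$, where $w_m$ is the coefficient of $t^m$. The map $H\rightarrow W$, $w\mapsto w_m$, either has a nonzero kernel or is bijective. Since $q$ is isotropic, in both cases there is $w\neq0$ with $q(w_m)=0$. This proves the claim.

The greatest common divisor in $L[t]$ of the coordinates of $w$ has degree less than $n$, so it is prime to $f$. Dividing by it preserves the three properties in the claim. So we may assume that the coordinates of $w$ are coprime. Let $d\leq n/2$ be the degree of $w$, and $w_d$ its leading coefficient. Then $q(w_d)=0$, and therefore $h(w_d)\neq0$ by the minimality of $n$. Thus $h(w)\in k[t]$ has degree exactly $3d$. It vanishes at $\theta$, so
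$$h(w)=fg,\qquad\deg g=3d-n\leq n/2.$$
The degree of $g$ is prime to $3$. Hence $g$ has an irreducible factor of degree $n_1\leq n/2$ prime to $3$. Let $\theta_1$ be a root of this factor. Then $w(\theta_1)$ is a common zero of $q$ and $h$ over $k(\theta_1)$, and it is nonzero because the coordinates of $w$ are coprime. This contradicts the minimality of $n$.
\end{proof}

\begin{corollary}\label{isotopy0} Theorem \ref{Isotopy} holds in characteristic $0$.
\end{corollary}
\begin{proof} Let $A$, $A'$ be division algebras with the same $f_3$ and $g_3$, and let $L\subset A'$ be a cubic subfield. Then $A'_L$ is reduced, so $A_L$ is reduced by (I3). By Proposition \ref{match}, an isotope of $A$ contains $L$ with form $Q'$. By Theorem \ref{pairs}, this isotope is isomorphic to $A'$.
\end{proof}

\section{\bf $R$-equivalence and the invariant $f_5$}
We need two more results. The first joins any two embeddings of a cubic field by a rational curve, after conjugation. The second shows that certain families of isotopes are constant.

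\begin{proposition}\label{rational} Let $(J,L)$ be a pair and $Y$ the variety of embeddings of $L$ into $J$. Then $Y$ is $k$-rational.
\end{proposition}
\begin{proof} Over $\overline{k}$, the points of $Y$ are the {\bf frames} $d=(d_1,d_2,d_3)$ of orthogonal primitive idempotents with sum $1$. So $Y$ is a form of $F_4/Spin_8$, and is irreducible of dimension $24$. Let $(e_1,e_2,e_3)$ be the frame of the given embedding; we view $e_1$ as an element of $J_L$. The elements of rank one in the Peirce $0$-space $e_1\times J_L$ form a smooth projective quadric $\mathcal{Q}$ of dimension $8$ over $L$. It is isotropic by (\ref{coord}), so $R_{L/k}(\mathcal{Q})$ is $k$-rational of dimension $24$.

For a frame $d$, put $\ell_i=e_i\times d_i$. Then $\ell_i$ lies in the Peirce $0$-space of $e_i$, and $\ell_i^{\#}=0$. The rule $d\mapsto([\ell_1],[\ell_2],[\ell_3])$ is compatible with the Galois action, so it defines a rational map $\psi:Y\dashrightarrow R_{L/k}(\mathcal{Q})$ over $k$. It suffices to show that $\psi$ is generically injective over $\overline{k}$.

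For orthogonal primitive idempotents $a$, $b$ and any $x$, formula (\ref{coord}) gives
$$a\times(b\times x)=T(a,x)\,b.$$
Let $M_i$ be the operator $x\mapsto\ell_i\times x$. For $i\neq j$ we get
$$M_j(d_i)=T(d_i,e_j)\,d_j,\qquad M_j(e_i)=T(e_i,d_j)\,e_j.$$
Put $\Pi=M_1M_3M_2$ and $\lambda=T(d_1,e_2)T(d_2,e_3)T(d_3,e_1)$. Then
$$\Pi(d_1)=\lambda d_1,\qquad M_1M_2M_3(e_1)=\lambda e_1.$$
The second equation expresses $\lambda$ in terms of the $\ell_i$. So the space $\ker(\Pi-\lambda)$ depends only on $\psi(d)$. Whenever it has dimension one, $d_1$ is its unique element of trace $1$. This is an open condition on $d$. By cyclic symmetry, we need only check that it holds for one frame with all $\ell_i\neq0$.

Write $J_{\overline{k}}=\mathcal{H}_3(C)$ with $e_i=e_{ii}$. Take $d_i=u_iu_i^t$, for the orthonormal column vectors
$$u_1=\tfrac17(-2,3,6)^t,\qquad u_2=\tfrac17(6,-2,3)^t,\qquad u_3=\tfrac17(3,6,-2)^t.$$
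Then $\ell_i=v_iv_i^t\neq0$, where $v_i$ is the vector product of the $i$-th basis vector with $u_i$. Let $P_i$ be the matrix of the vector product with $v_i$. We have $M_i(x)=P_ix^tP_i^t$; this follows from (\ref{coord}) for a basis vector, and in general by $SO_3$-equivariance. So $\Pi(x)=Px^tP^t$ with $P=P_1P_3P_2$.

The matrix $P$ is singular. Since $\Pi(e_1)=(6/7)^6e_1$ and $\Pi(d_1)=(3/7)^6d_1$, its other eigenvalues are $a=\pm(6/7)^3$ and $b=\pm(3/7)^3$, and $\lambda=b^2$. The space $\mathcal{H}_3(C)$ is the sum of the symmetric $3\times3$ matrices and seven copies of the alternating ones. On the first summand, the nonzero eigenvalues of $\Pi$ are $a^2$, $ab$ and $b^2$, each occurring once. On the other summands, the only nonzero eigenvalue is $-ab$. Hence $\lambda$ is a simple eigenvalue.
\end{proof}

\noindent
The proof of the next lemma follows the usual argument for bundles with anisotropic generic fibre on the projective line (cf. \cite{RR}).

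\begin{lemma}\label{constant} Let $A$ be an Albert division algebra over $k$, and let $\cA$ be an isotope of $A_{k(t)}$ with $f_5(\cA)=f_5(A)_{k(t)}$. Then $\cA\cong(A_1)_{k(t)}$ for an Albert algebra $A_1$ over $k$ with $g_3(A_1)=g_3(A)$.
\end{lemma}
\begin{proof} Write $\cA=A_{k(t)}^{[c]}$. For a closed point $P$ of $\mathbb{P}^1_k$, let $\cO_P=\kappa[[\pi]]$ be the completed local ring and $K_P$ its field of fractions. We choose a lattice in $\cA_{K_P}$ which is an Albert algebra over $\cO_P$.

For almost all $P$, the element $c$ is invertible in $A\otimes\cO_P$, and we take this lattice. Let $P$ be one of the remaining points. If $A_{\kappa}$ is a division algebra, then $c=\pi^mc_0$ with $c_0$ invertible in $A\otimes\cO_P$, and we take $\pi^m(A\otimes\cO_P)$. If $A_{\kappa}$ is reduced, then $\cA_{K_P}$ and $A_{K_P}$ are reduced and have the same $f_3$ and $f_5$. They are isomorphic by (I2), and we take the image of $A\otimes\cO_P$ under an isomorphism.

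These lattices define a bundle $\cE$ of Albert algebras on $\mathbb{P}^1_k$ with generic fibre $\cA$. Its trace form is nondegenerate, so $\deg\cE=0$. The norm of a global section is constant, and the norm of $\cA$ is anisotropic. Hence a nonzero global section vanishes nowhere, and $\cE$ has no line subbundle of positive degree. Therefore $\cE$ is a trivial vector bundle, and $A_1=H^0(\mathbb{P}^1_k,\cE)$ satisfies $(A_1)_{k(t)}=\cA$. The classes $g_3(A_1)$ and $g_3(A)$ agree over $k(t)$, so they are equal.
\end{proof}

\begin{theorem}\label{main0} Theorem \ref{Main} holds in characteristic $0$.
\end{theorem}
\begin{proof} Let $A$, $A'$ be division algebras with the same three invariants. By Corollary \ref{isotopy0}, $A'\cong A^{[c]}$ for some $c\in A$. Let $L\subset A$ be a cubic subfield containing $c$. By Lemma \ref{scale}, $L$ also embeds in $A'$. So we have pairs $(A,L)$ and $(A',L)$, with forms $Q$ and $Q'$.

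Apply Proposition \ref{match} to a reduced algebra with invariant $f_3(A)$. We get two reduced algebras containing $L$, with forms $Q$ and $Q'$ respectively. By (\ref{Qf}), both have the invariants $f_3(A)$ and $f_5(A)$, so they are isomorphic by (I2). Thus a single reduced algebra $J$ admits two embeddings $\iota_0,\iota_1:L\rightarrow J$, with forms $Q$ and $Q'$.

By Proposition \ref{rational}, the variety $Y$ of embeddings of $L$ into $J$ has a dense open subset isomorphic to an open subset of affine space. The group {\bf Aut}$(J)$ is transitive on $Y$ and has dense rational points. So we can move each of $\iota_0$, $\iota_1$ into this open set by an automorphism of $J$, which does not change its form. Joining the two points by a line, we obtain an embedding $\iota_t:L(t)\rightarrow J_{k(t)}$ which is regular at $t=0$ and $t=1$, with values $\iota_0$ and $\iota_1$. Let $Q_t$ be its form.

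By Proposition \ref{match} over $k(t)$, an isotope $\cA$ of $A_{k(t)}$ contains $L(t)$ with form $Q_t$. By (\ref{Qf}), $f_5(\cA)=f_5(J)_{k(t)}=f_5(A)_{k(t)}$. Lemma \ref{constant} gives $\cA\cong(A_1)_{k(t)}$, where $A_1$ is a division algebra with $g_3(A_1)=g_3(A)$.

The image in $(A_1)_{k(t)}$ of a nonzero element of $L$ has constant nonzero norm. As the norm of $A_1$ is anisotropic, this image is regular at $t=0$ and $t=1$. So the embedding of $L(t)$ specializes to two embeddings of $L$ into $A_1$. For $i=0,1$, the embeddings into $(A_1)_{k(t)}$ and $J_{k(t)}$ give two nondegenerate quadratic forms over the local ring of $L[t]$ at $t=i$, both with generic fibre $Q_t$. Such forms have isometric reductions (\cite{Lam}, Chap. VI, \S 1). Hence the two embeddings of $L$ into $A_1$ have forms $Q$ and $Q'$. Theorem \ref{pairs}, applied twice, gives $A\cong A_1\cong A'$.
\end{proof}

\section{\bf Fields of positive characteristic}
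We now complete the proofs of Theorems \ref{Main} and \ref{Isotopy}. Let $k$ have characteristic $p>0$, and let $A$, $A'$ be Albert division algebras over $k$ with the same $f_3$ and $g_3$. The field $k$ is then infinite.

Let $R$ be a complete discrete valuation ring with residue field $k$ and field of fractions $K$ of characteristic $0$. Albert algebras over $R$ correspond to torsors under the split group scheme of type $F_4$ (\cite{GPR}), which is smooth. So by (\cite{SGA3}, Exp. XXIV, 8.1), every Albert algebra over $k$ lifts to $R$, uniquely up to isomorphism. The same holds for finite unramified extensions of $R$. Let $\cA$, $\cA'$ be the lifts of $A$, $A'$.

\begin{lemma}\label{lift} The algebras $\cA_K$ and $\cA'_K$ have the same $f_3$ and $g_3$. If $f_5(A)=f_5(A')$, they also have the same $f_5$.
\end{lemma}
\begin{proof} Let $L\subset A$ be a separable cubic subfield and $R_L$ the corresponding unramified extension of $R$. Both $A_L$ and $A'_L$ are reduced. By (I2), $A'_L\cong A_L^{[c]}$ for some $c$, and we can take $c=1$ if $f_5(A)=f_5(A')$. Lift $c$, taking the lift $1$ in the latter case. By uniqueness of lifts, $\cA'\otimes R_L$ is an isotope of $\cA\otimes R_L$, and is isomorphic to it in the latter case. An extension of degree $3$ does not identify distinct quadratic forms. This proves the assertions on $f_3$ and $f_5$.

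To compare the invariants mod $3$, we may make a separable extension of $k$ of degree dividing $4$, and so assume that $A$ and $A'$ are first constructions. Algebras of degree $3$ are cyclic, so $A=J((\chi,a),\lambda)$ with $\chi\in H^1(k,\mathbb{Z}/3)$ and $a,\lambda\in k^*$. By uniqueness of lifts, $\cA=J((\widetilde{\chi},\widetilde{a}),\widetilde{\lambda})$, where $\widetilde{\chi}$ is the unramified lift of $\chi$, and $\widetilde{a},\widetilde{\lambda}\in R^*$ lift $a,\lambda$. There is a homomorphism
$$i:H^3(k,\mathbb{Z}/3(2))\rightarrow H^3(K,\mathbb{Z}/3(2)),\qquad\chi\cup(a)\cup(\lambda)\mapsto\widetilde{\chi}\cup(\widetilde{a})\cup(\widetilde{\lambda}).$$
It is inflation if $p\neq3$, and is due to Kato (\cite{Ka}) if $p=3$. So $g_3(\cA_K)=i(g_3(A))$, and similarly for $A'$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Main} and \ref{Isotopy}] Let $v$ be the valuation of $K$. Since the norm of $A$ is anisotropic, $v(N(x))$ is divisible by $3$ for all nonzero $x\in\cA_K$, and
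$$\cA=\{x\in\cA_K\mid v(N(x))\geq0\}.$$
The same holds for $\cA'$. By Lemma \ref{lift} and Corollary \ref{isotopy0}, there is a norm similarity $\phi:\cA_K\rightarrow\cA'_K$. Its multiplier $N'(\phi(1))$ has valuation divisible by $3$, so after scaling $\phi$ we may assume that it is a unit. Then $\phi(\cA)=\cA'$, and $\phi$ reduces to a norm similarity $A\rightarrow A'$. This proves Theorem \ref{Isotopy}.

If also $f_5(A)=f_5(A')$, then by Theorem \ref{main0} we can take $\phi$ to be an isomorphism. Its reduction is a norm similarity which maps $1$ to $1$, and hence is an isomorphism. This proves Theorem \ref{Main}.
\end{proof}

\section{\bf Groups of type $F_4$, $E^{78}_{7,1}$ and $E^{78}_{8,2}$}
In this section $k$ is arbitrary, unless stated otherwise.

\begin{proof}[Proof of Corollary \ref{F4}] The map $A\mapsto\text{\bf Aut}(A)$ is a bijection from isomorphism classes of Albert algebras to isomorphism classes of groups of type $F_4$ (\cite{KMRT}, 26.18). So the first assertion is Theorem \ref{Main}.

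A torsor under {\bf Aut}$(A)$ is the variety of isomorphisms from $A$ to some Albert algebra $A'$. If it has a zero-cycle of degree one, then $A$ and $A'$ become isomorphic over an extension of odd degree, and over an extension of degree prime to $3$. The first extension shows that they have the same $f_3$ and $f_5$, by Springer's theorem. The second shows that they have the same $g_3$, by restriction and corestriction. So $A\cong A'$, and the torsor is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{E8}] A simply connected, strongly inner group of type $E_6$ is the group {\bf Isom}$(A)$ of norm isometries of an Albert algebra $A$. Two such groups are isomorphic if and only if the algebras are isotopic. A simply connected group with index $E^{78}_{7,1}$ or $E^{78}_{8,2}$ has semisimple anisotropic kernel {\bf Isom}$(A)$ for an Albert division algebra $A$, and the groups with either index are classified by the isotopy class of $A$ (see \cite{T}, \cite{TW} and \cite{Th1}, \S\S 1, 2). Now apply Theorem \ref{Isotopy}.
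\end{proof}

\noindent
For first constructions, $f_3$ and $f_5$ are hyperbolic, so the main theorem takes the following form.

\begin{corollary} Let $D$, $D'$ be central simple $k$-algebras of degree $3$ and $\lambda,\lambda'\in k^*$. Then $J(D,\lambda)\cong J(D',\lambda')$ if and only if $[D]\cup(\lambda)=[D']\cup(\lambda')$. In particular, $D'_+$ embeds in $J(D,\lambda)$ if and only if $[D]\cup(\lambda)\in[D']\cup(k^*)$.
\end{corollary}
\begin{proof} The first assertion follows from Theorem \ref{Main} and (I3). For the second, recall that an Albert algebra contains $D'_+$ if and only if it is isomorphic to $J(D',\lambda')$ for some $\lambda'\in k^*$.
\end{proof}

\noindent
Finally, we can describe the cubic subfields of an Albert algebra. Its {\bf reduced model} is the reduced Albert algebra with the same $f_3$ and $f_5$ (see \cite{PR1}).

\begin{corollary} Let $k$ have characteristic $0$, and let $A$ be an Albert division algebra with reduced model $J$. A cubic field $L$ embeds in $A$ if and only if it splits $g_3(A)$ and embeds in $J$. In that case, $Q$ gives a bijection from the $Aut(A)$-orbits of embeddings $L\rightarrow A$ to the isometry classes of the forms of embeddings $L\rightarrow J$.
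\end{corollary}
\begin{proof} Suppose $L$ embeds in $A$ with form $Q$. Then $L$ splits $g_3(A)$. By Proposition \ref{match}, $L$ embeds with form $Q$ in an isotope of $J$, and this isotope is isomorphic to $J$ by (\ref{Qf}) and (I2).

Conversely, suppose $L$ splits $g_3(A)$ and embeds in $J$ with form $Q$. By Proposition \ref{match}, $L$ embeds with form $Q$ in an isotope of $A$. This isotope is isomorphic to $A$ by (\ref{Qf}) and Theorem \ref{Main}. The injectivity of the map on orbits is Theorem \ref{pairs}.
\end{proof}

\begin{thebibliography}{KMRT}
\bibitem[ACP]{ACP} S. Alsaody, V. Chernousov, A. Pianzola, {\it On the Tits-Weiss conjecture and the Kneser-Tits conjecture for $E^{78}_{7,1}$ and $E^{78}_{8,2}$} (with an appendix by R. M. Weiss), Forum Math. Sigma {\bf 9} (2021), e75.
\bibitem[CLP]{CLP} V. Chernousov (joint work with A. Lourdeaux and A. Pianzola), {\it New evidence that cohomological invariants might determine Albert algebras/groups of type $F_4$ uniquely up to isomorphism}, lecture at BIRS, June 2022.
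\bibitem[GP]{GP} S. Garibaldi, H. P. Petersson, {\it Outer automorphisms of algebraic groups and a Skolem-Noether theorem for Albert algebras}, Doc. Math. {\bf 21} (2016), 917--954.
\bibitem[GPR]{GPR} S. Garibaldi, H. P. Petersson, M. L. Racine, {\it Albert algebras over commutative rings}, Cambridge University Press, 2024.
\bibitem[GPS]{GPS} S. Garibaldi, V. Petrov, N. Semenov, {\it Shells of twisted flag varieties and the Rost invariant}, Duke Math. J. {\bf 165} (2016), 285--339.
\bibitem[Ka]{Ka} K. Kato, {\it Galois cohomology of complete discrete valuation fields}, Lecture Notes in Math. {\bf 967}, Springer, 1982, 215--238.
\bibitem[KMRT]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost, J.-P. Tignol, {\it The book of involutions}, AMS Colloquium Publications {\bf 44}, 1998.
\bibitem[L]{Lam} T. Y. Lam, {\it Introduction to quadratic forms over fields}, Graduate Studies in Math. {\bf 67}, AMS, 2005.
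\bibitem[MS]{MS} A. S. Merkurjev, A. A. Suslin, {\it $K$-cohomology of Severi-Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 46} (1982), 1011--1046.
\bibitem[P1]{P1} H. P. Petersson, {\it Structure theorems for Jordan algebras of degree three over fields of arbitrary characteristic}, Comm. Algebra {\bf 32} (2004), 1019--1049.
\bibitem[P2]{P2} H. P. Petersson, {\it A survey on Albert algebras}, Transform. Groups {\bf 24} (2019), 219--278.
\bibitem[PR1]{PR1} H. P. Petersson, M. L. Racine, {\it Reduced models of Albert algebras}, Math. Z. {\bf 223} (1996), 367--385.
\bibitem[PR2]{PR2} H. P. Petersson, M. L. Racine, {\it An elementary approach to the Serre-Rost invariant of Albert algebras}, Indag. Math. {\bf 7} (1996), 343--365.
\bibitem[PR3]{PR3} H. P. Petersson, M. L. Racine, {\it The Serre-Rost invariant of Albert algebras in characteristic three}, Indag. Math. {\bf 8} (1997), 543--548.
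\bibitem[PST]{PST} R. Parimala, R. Sridharan, M. Thakur, {\it A classification theorem for Albert algebras}, Trans. Amer. Math. Soc. {\bf 350} (1998), 1277--1284.
\bibitem[PT]{PT} H. P. Petersson, M. Thakur, {\it Homogeneous Freudenthal algebras and the first Tits construction}, arXiv:2603.17649.
\bibitem[R1]{R1} M. Rost, {\it A (mod $3$) invariant for exceptional Jordan algebras}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 313} (1991), 823--827.
\bibitem[R2]{R2} M. Rost, {\it On the classification of Albert algebras}, preprint, 2002.
\bibitem[RR]{RR} M. S. Raghunathan, A. Ramanathan, {\it Principal bundles on the affine line}, Proc. Indian Acad. Sci. Math. Sci. {\bf 93} (1984), 137--145.
\bibitem[Se]{Se} J.-P. Serre, {\it Cohomologie galoisienne: progr\`es et probl\`emes}, Ast\'erisque {\bf 227} (1995), 229--257.
\bibitem[SGA3]{SGA3} M. Demazure, A. Grothendieck, {\it Sch\'emas en groupes III}, Lecture Notes in Math. {\bf 153}, Springer, 1970.
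\bibitem[SV]{SV} T. A. Springer, F. D. Veldkamp, {\it Octonions, Jordan algebras and exceptional groups}, Springer, 2000.
\bibitem[T]{T} J. Tits, {\it Strongly inner anisotropic forms of simple algebraic groups}, J. Algebra {\bf 131} (1990), 648--677.
\bibitem[Th1]{Th1} M. Thakur, {\it $R$-triviality of some exceptional groups}, arXiv:1704.07811.
\bibitem[Th2]{Th2} M. Thakur, {\it Albert algebras and the Tits-Weiss conjecture}, Trans. Amer. Math. Soc. {\bf 375} (2022).
\bibitem[TW]{TW} J. Tits, R. M. Weiss, {\it Moufang polygons}, Springer, 2002.
\end{thebibliography}
\end{document}
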